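\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,enumerate}

\title[A reciprocity law and an Euler system on Shimura curves]{An explicit reciprocity law for Eisenstein--Iwasawa classes and an Euler system on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{reclaw}{Reciprocity Law}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\newcommand{\EI}{\mathcal{EI}}
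\newcommand{\EK}{\mathrm{EK}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\hT}{\mathrm{ht}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qp}{{\QQ_p}}
\newcommand{\Zp}{{\ZZ_p}}
\newcommand{\Cp}{{\CC_p}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\numberwithin{equation}{subsection}

\begin{document}

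\begin{abstract}
We prove an explicit reciprocity law for the Eisenstein--Iwasawa classes of abelian schemes, in every dimension and without any condition on the reduction. It relates them to coherent Eisenstein--Kronecker classes. As an application we construct an integral Euler system of Kato's type on compact Shimura curves, where there are no modular units, and we show that its dual exponentials are twisted $L$-values.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The aim of this paper is to prove an explicit reciprocity law for the Eisenstein--Iwasawa classes of abelian schemes of arbitrary dimension, and to use it to obtain an analogue of Kato's Euler system on compact Shimura curves.

Let $A\to X$ be an abelian scheme of relative dimension $d$ with $p$-adic Tate module $\sH$. Kings \cite{Ki} attached to a torsion section $t$ a class
\[
\EI(t)\in H^{2d-1}(X,\Lambda(\sH\langle t\rangle)(d))
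\]
with values in the measures on the torsor $\sH\langle t\rangle$ of $p$-power division points of $t$. He showed that its moments are realizations of motivic Eisenstein classes. For $d=1$ the class comes from Siegel units, and its arithmetic applications pass through explicit reciprocity laws \cite{Ka04,KLZ}. For $d>1$ Kings posed the problem of describing $\EI(t)$ and hoped for comparable applications. There are two obstacles. The degree $2d-1$ is too large, and there is no unit whose logarithmic derivative could appear in a reciprocity law.

The remedy for the first is known. If a group $\Gamma$ of automorphisms of $A$ fixes $t$, then $\EI(t)$ lifts to equivariant cohomology, and a class $\gamma\in H_{d-1}(\Gamma,\ZZ)$ lowers the degree to $d$. Suppose that $\Gamma$ acts trivially on $\omega:=\det\Lie(A)^*$. Then $\gamma$ also turns the coherent Eisenstein--Kronecker class of Kings and Sprang \cite{KS} into a section $\EK(t)(\gamma)$ of $\omega$. We show that this section is the missing logarithmic derivative.

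To state this, we pull back to a $p$-adic affinoid $S$, where one has the Hodge--Tate filtration $W=\Lie(A)(1)\subset\sH\otimes\cO$. A \emph{coordinate} is an analytic function $f$ on $\sH\langle t\rangle$ with values in a torsor under a line bundle $\sM$ (see Definition \ref{def:coordinate}). The torsor has a class $[f]\in H^1(S,\sM)$, and $d$ coordinates have a Jacobian $J(f_1,\dots,f_d)$ in the directions of $W$.

\begin{reclaw}[see Theorem \ref{thm:reciprocity}]
For $\Gamma$-invariant coordinates $f_1,\dots,f_d$ one has
\[
\Big(\int J(f_1,\dots,f_d)\,d\EI(t)\Big)\Big/\gamma\;=\;\pm\,[f_1]\cup\dots\cup[f_d]\otimes\EK(t)(\gamma).
\]
\end{reclaw}

The prime $p$ and the reduction of $A$ are arbitrary. The proof rests on a local description of the polylogarithm: after extension of scalars to $\cO$, it is the Gysin image of a class of degree $d-1$ whose constant term is the Eisenstein--Kronecker class (Propositions \ref{prop:gysin} and \ref{prop:constant}).

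For the application, let $O_B$ be a maximal order in an indefinite quaternion division algebra over $\QQ$. Let $N$ be divisible by $p$ and by the discriminant, and let $X$ be the Shimura curve of full level $N$. The principal congruence subgroup $\Gamma\subset O_B^\times$ of level $N$ has two roles. It acts on the universal abelian surface, and it is the fundamental group of each component of $X(\CC)$. Put
\[
X_m:=X\times\Spec\QQ(\mu_m),\qquad \bT:=H^1(X_{\overline\QQ},\Zp(1)),\qquad \bL(s):=\sum_{(n,Nm)=1}T_n^*\,n^{-s},
\]
where $T_n$ is the Hecke correspondence on $X_m$. We write $\langle n\rangle$ for the diamond operator. Each $\gamma\in\Gamma$ defines two complex conjugate loops $\gamma^+,\gamma^-$ on $X_m(\CC)$ (see Section \ref{sec:shimura}).

\begin{maintheorem}[see Proposition \ref{prop:norm} and Theorem \ref{thm:main}]
Let $c>1$ be prime to $N$. For $m$ prime to $c$, the Eisenstein--Iwasawa classes of the universal abelian surface define homomorphisms
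\[
\bz_m:\Gamma\to H^1(\QQ(\mu_m),\bT)
\]
with the following properties.
\begin{enumerate}[\rm(1)]
\item For a prime $\ell\nmid c$, the corestriction of $\bz_{m\ell}(\gamma)$ is $\bz_m(\gamma)$ if $\ell\mid Nm$. Otherwise it is
\[
\big(1-\ell^{-1}T_{\ell*}+\ell^{-1}\langle\ell\rangle_*\big)\,\bz_m(\gamma).
\]
\item The dual exponential $\exp^*\bz_m(\gamma)\in H^0(X_m,\Omega^1)\otimes\Qp$ lies in $H^0(X_m,\Omega^1)$. For every antiholomorphic $1$-form $\psi$ on $X_m(\CC)$ one has
\[
\int_{X_m(\CC)}\exp^*\bz_m(\gamma)\wedge\psi=\pm\int_{\gamma^+-\gamma^-}\big(c^4-c^2\langle c\rangle_*\big)\,\bL(1)\,\psi .
\]
\end{enumerate}
\end{maintheorem}

Kato's classes \cite{Ka04} are cup products of Siegel units, and $X$ has neither cusps nor non-constant units. One can transport classes from modular curves along an isogeny of Jacobians, as Ramakrishnan \cite{Ra} did for Beilinson's elements. But the isogeny is not canonical and does not preserve the lattice $\bT$. To our knowledge no Euler system of this type had been constructed on a Shimura curve itself.

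We owe several ideas to earlier work. Equivariant polylogarithms appear in \cite{NS,BKL,BCG,KS}. The model for our classes is the construction of Sharifi and Venkatesh \cite{SV}, who obtain Beilinson--Kato elements from the action of $\mathrm{GL}_2(\ZZ)$ on the square of the universal elliptic curve. Xu \cite{Xu} developed such cocycles for more general abelian families, with values in differential forms and in Milnor $K$-theory. Earlier reciprocity laws in this area \cite{Ka99,Ka04,Wa,LW,LO} concern classes built from units. Our computation in Section \ref{sec:local} is a relative version, with Banach coefficients, of one familiar from the $p$-adic Simpson correspondence and from geometric Sen theory \cite{Fa,Pa,RC}. The complex computation is an unfolding in the manner of Godement and Jacquet. For modular curves, formulas of the same shape are in \cite{DPV,Br}.

The results have clear limits. We treat weight two over $\QQ$, and for a single newform we claim no bound on Selmer groups beyond Kato's. Our description of $\EI(t)$ is local and $p$-adic; it is not a description by units.

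\section{Notations and set up}

\subsection{The geometric situation}\label{sec:setup}
Fix a prime $p$. Let $X$ be a smooth separated $\QQ$-scheme of finite type, and let $\pi:A\to X$ be an abelian scheme of relative dimension $d\ge1$ with Tate module $\sH$. Put $\omega:=\pi_*\Omega^d_{A/X}$. Let $\Gamma$ be a group of automorphisms of the abelian scheme $A$ which acts trivially on $\omega$. Fix $c>1$ prime to $p$ and put
\[
D:=A[c],\qquad U:=A\setminus D,\qquad \alpha:=c^{2d}[0]-[D].
\]

We write $H^i(Y,\Gamma;\sG)$ for equivariant cohomology. For $p$-adic sheaves on schemes we use continuous \'etale cohomology. If $\Gamma$ acts trivially on $Y$ and on $\sG$, then $\gamma\in H_j(\Gamma,\ZZ)$ defines the slant product
\[
H^i(Y,\Gamma;\sG)\to H^{i-j}(Y,\sG),\qquad z\mapsto z/\gamma .
\]
In an equation, $\pm$ denotes a sign which depends only on $d$ and on conventions.

\subsection{Hodge--Tate theory}\label{sec:HT}
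On rigid spaces we use the $v$-topology \cite{Sch17} and the completed structure sheaves $\cO^+\subset\cO$. A vector bundle and its extension of scalars to $\cO$ have the same name. The higher cohomology of $\cO^+$ on an affinoid perfectoid space is almost zero, so the cohomology of $\cO$ agrees with its pro-\'etale cohomology.

Let $L/\Qp$ be finite and let $S$ be a smooth rigid space over $L$ with a morphism to $X$. We write $A$ also for its pull-back to $S$. We use the following standard facts.

\begin{enumerate}[(HT1)]
\item Let $Y$ be smooth over a complete algebraically closed extension of $\Qp$, and let $\eta$ be the projection from the $v$-site to the \'etale site. Then $R^i\eta_*\cO(i)\cong\Omega^i_Y$, functorially and compatibly with products. The Kummer class $\kappa(u)$ of a unit $u$ corresponds to $du/u$ \cite[Proposition 3.23, Lemma 3.24]{Sch13b}.
\item On $S$ there is an exact sequence
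\[
0\to W\to\sH\otimes\cO\to\Lie(A^\vee)^*\to0,\qquad W:=\Lie(A)(1),
\]
which is functorial in $A$ and compatible up to sign with duality. At a geometric point, the inclusion of $W$ is up to sign dual to the map $H^1(A,\Zp)\to H^0(A,\Omega^1)(-1)$ given by (HT1).
\item One has $H^1(S,\cO(1))=H^0(S,\Omega^1_S)$ for affinoid $S$. The class of the extension in (HT2) is up to sign the Kodaira--Spencer map $\Lie(A^\vee)^*\to\Lie(A)\otimes\Omega^1_S$.
\item Let $Y$ be a smooth projective curve over $L$ and $z\in H^1(L,H^1(Y_{\overline L},\Qp(1)))$. The image of $z$ in $H^1(L,H^0(Y,\Omega^1)\otimes_L\Cp)$ is $\pm\log\cyc\cup\exp^*z$ \cite[II, Theorem 1.4.1]{Ka93}.
\end{enumerate}

For (HT2) and (HT3) one takes the graded piece of degree zero of the relative de Rham comparison, with its Higgs field, and uses the Faltings extension. See \cite[Corollary 6.14, Proposition 6.16, Theorem 8.8]{Sch13a} and \cite[Section 2.2]{CS}.

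\section{The equivariant classes}

\subsection{The Eisenstein--Iwasawa class}
Let $\sT:=\varprojlim_{[p]}A$. This is an $\sH$-torsor over $A$, and the integral logarithm sheaf $\cL$ of \cite{Ki} is the pro-sheaf of $\Zp$-valued measures on it. By \cite[Theorem 5.2.3]{Ki}, $R^i\pi_*\cL$ is Mittag-Leffler zero for $i<2d$, and $R^{2d}\pi_*\cL(d)=\Zp$. Purity and the equivariant localization sequence therefore give an exact sequence
\[
0\to H^{2d-1}(U,\Gamma;\cL(d))\xrightarrow{\mathrm{res}}H^0(D,\cL)^\Gamma\to H^0(X,\Zp).
\]
As $[p]$ is bijective on $D$, the torsor $\sT$ has a canonical section over $D$. Thus $\alpha$ defines an element of $H^0(D,\cL)^\Gamma$ of degree zero.

\begin{definition}
Let $\pol\in H^{2d-1}(U,\Gamma;\cL(d))$ be the class with residue $\alpha$, and let $\pol^0$ be its image in $H^{2d-1}(U,\Gamma;\Zp(d))$. For a torsion section $t:X\to U$ fixed by $\Gamma$, we put $\sH\langle t\rangle:=t^*\sT$ and $\EI(t):=t^*\pol$.
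\end{definition}

Let $Z\subset U$ be a $\Gamma$-stable subscheme which is finite \'etale over $X$, and let $F:\sT|_Z\to\Zp(j)$ be continuous and $\Gamma$-invariant. Integrating $F$ against $\pol|_Z$ and taking the trace to $X$ gives a class
\[
I(Z,F)\in H^{2d-1}(X,\Gamma;\Zp(d+j)).
\]
It is additive in $Z$ and compatible with base change.

\begin{lemma}[Distribution relation]\label{lem:distribution}
Let $\varphi:A\to A'$ be a $\Gamma$-equivariant isogeny of degree prime to $c$. Then the trace of $\pol|_{\varphi^{-1}U'}$ is $\pol'$. In particular
\[
I(\varphi^{-1}Z',F\circ\varphi)=I(Z',F).
\]
\end{lemma}
\begin{proof}
The trace is formed using the push-forward of measures $\cL\to\varphi^*\cL'$. The isogeny maps $D$ isomorphically to $D'$, and $\pol$ has no residue at the other points of $\varphi^{-1}D'$. So the trace has residue $\alpha'$.
\end{proof}

\subsection{The Eisenstein--Kronecker class}
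We need the class of \cite{KS} only with trivial coefficients. We characterize it by trace invariance, as is done for the classes in \cite{SV}. Put $a:=c+1$. Let $\theta$ be the operator on the cohomology of $U$ which restricts to $[a]^{-1}U$ and takes the trace along $[a]$. It acts on the whole localization sequence, and it fixes $\pol^0$ by Lemma \ref{lem:distribution}.

Write $\Omega^d:=\Omega^d_{A/X}$. A point of $D$ with local equations $z_1,\dots,z_d$ has the fundamental class $[dz_1\cdots dz_d/z_1\cdots z_d]$. So $\alpha$ defines a $\theta$-invariant class
\[
[\alpha]\in H^d_D(A,\Omega^d)^\Gamma=H^d_D(A,\Gamma;\Omega^d).
\]

\begin{lemma}\label{lem:EK}
Let $X$ be affine. There is a unique $\theta$-invariant class $\EK\in H^{d-1}(U,\Gamma;\Omega^d)$ with residue $[\alpha]$. On a fibre over $\CC$ or $\Cp$, these two properties also characterize $\EK$ in analytic cohomology.
\end{lemma}
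\begin{proof}
The trace along $[a]$ acts on $H^i(A,\Omega^d)$ by $a^{d-i}$. Hence $\theta-1$ is invertible on $H^{d-1}(A,\Gamma;\Omega^d)$ and on the kernel of $H^d(A,\Gamma;\Omega^d)\to H^d(A,\Omega^d)$. The image of $[\alpha]$ lies in this kernel, because $\alpha$ has degree zero. Being $\theta$-invariant, it vanishes. So $[\alpha]$ is the residue of some class, which we can correct by an element of $H^{d-1}(A,\Gamma;\Omega^d)$ to make it $\theta$-invariant. The result is unique because $\theta-1$ is injective on the image of that group, being annihilated there by a polynomial with non-zero constant term. By GAGA the same argument gives uniqueness in analytic cohomology.
\end{proof}

\begin{definition}
For $\gamma\in H_{d-1}(\Gamma,\ZZ)$ we put $\EK(t)(\gamma):=(t^*\EK)/\gamma\in H^0(X,\omega)$. By uniqueness these sections glue if $X$ is not affine.
\end{definition}

\section{The explicit reciprocity law}

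In this section $S$ is as in Section \ref{sec:HT}.

\subsection{The analytic logarithm sheaf}\label{sec:analytic-log}
Let $\sR^+$ be the $p$-adic completion of the symmetric algebra of $p^{-2}\sH\otimes\cO^+$, and let
\[
\sR=\cO\langle p^{-2}\sH\rangle:=\sR^+[1/p].
\]
Locally this is a Tate algebra in $2d$ variables. For $h\in\sH\otimes\cO^+$ the series $\exp(h)$ converges in $1+p^2\sR^+$, and $\exp(h)-1$ is $h$ times a unit.

\begin{definition}
The \emph{analytic logarithm sheaf} $\sF$ is the invertible $\sR$-module on $A$ with generators $[y]$ for $y\in\sT$ and relations $[y+h]=\exp(h)[y]$ for $h\in\sH$. We put $\sP:=\sF/W\sF$.
\end{definition}

The rule $\delta_y\mapsto[y]$ maps $\cL$ to $\sF$, and we keep the names $\pol$ and $\EI(t)$ for the images of these classes. The augmentation $\varepsilon:\sF\to\cO$, which kills $\sH\sF$ and sends $[y]$ to $1$, factors through $\sP$.

Locally $\sH\otimes\cO^+$ has an \emph{adapted basis}, that is, one whose first $d$ members span $W$. To see this, trivialize $\sH$ and pass to the locus where a given Pl\"ucker coordinate of $W$ has maximal absolute value. It follows that the Koszul complex
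\[
\sK:=\big[\sF\otimes\textstyle\bigwedge^dW\to\dots\to\sF\otimes W\to\sF\big],
\]
placed in degrees $-d,\dots,0$, is a resolution of $\sP$. We have $\bigwedge^dW=\omega^{-1}(d)$. So the projection of $\sK$ to its first term defines a \emph{Gysin map}
\[
g:\sP\otimes\omega\to\sF(d)[d]
\]
in the $\Gamma$-equivariant derived category.

\subsection{Coordinates and Jacobians}
The torsor $\sT$ is contained in the bundle of closed polydiscs
\[
\sB:=\sT\times^{\sH}(p^{-2}\sH\otimes\cO^+).
\]
Let $\sC$ be the sheaf on $A$ of analytic functions on $\sB$, and $\sC^+$ the subsheaf of power series with coefficients in $\cO^+$. The derivatives $\partial_h$ with $h\in p^{-2}\sH$ preserve $\sC^+$. By Taylor's formula there is therefore a continuous pairing $\sF\otimes\sC\to\cO$ with
\begin{equation}\label{eq:pairing}
\langle[y],f\rangle=f(y),\qquad \langle hv,f\rangle=\langle v,\partial_hf\rangle .
\end{equation}
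On $\cL$ it is integration, and $\langle-,1\rangle=\varepsilon$.

\begin{definition}\label{def:coordinate}
Let $Y\to A$ be a morphism. A \emph{coordinate} over $Y$ consists of an invertible $\cO$-module $\sM$ on $Y$, an $\sM$-torsor $\sE$, and an analytic map $f:\sB|_Y\to\sE$. We write $[f]\in H^1(Y,\sM)$ for the class of $\sE$, and $d_Wf\in\sC\otimes W^*\otimes\sM$ for the derivative of $f$ along $W$. The \emph{Jacobian} of $d$ coordinates is
\[
J(f_1,\dots,f_d):=d_Wf_1\wedge\dots\wedge d_Wf_d\in\sC\otimes\omega(-d)\otimes\sM_1\otimes\dots\otimes\sM_d .
\]
\end{definition}

\begin{lemma}\label{lem:jacobian}
Let $\sM:=\sM_1\otimes\dots\otimes\sM_d$ and $J:=J(f_1,\dots,f_d)$. On $Y$ the composition
\[
\sP\otimes\omega\xrightarrow{\ g\ }\sF(d)[d]\xrightarrow{\langle-,J\rangle}\sM\otimes\omega[d]
\]
is $\varepsilon$ followed by the cup product with $\pm[f_1]\cup\dots\cup[f_d]$. If all the data are $\Gamma$-equivariant, this holds in the equivariant derived category.
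\end{lemma}
\begin{proof}
Write $\sE_i$ as the preimage of $1$ in an extension $0\to\sM_i\to\widetilde\sE_i\to\cO\to0$. The complex $E_i:=[\sM_i\to\widetilde\sE_i]$, in degrees $-1$ and $0$, is a resolution of $\cO$. Its projection to $\sM_i[1]$ represents $\pm[f_i]$. Hence $E:=E_1\otimes\dots\otimes E_d$ is a resolution of $\cO$ whose projection to $\sM[d]$ represents $\pm[f_1]\cup\dots\cup[f_d]$.

Let $\mathrm{DR}:=\sC\otimes\bigwedge^\bullet W^*$ be the de Rham complex along $W$. The image of $f_i\in\sC\otimes\widetilde\sE_i$ in $\sC$ is $1$, and $f_i\pm d_Wf_i$ is a cocycle of degree $0$ in $\mathrm{DR}\otimes E_i$. The product of these $d$ cocycles is a cocycle of degree $0$ in $\mathrm{DR}\otimes E$. By \eqref{eq:pairing} the differentials of $\sK$ and $\mathrm{DR}$ are adjoint. So this cocycle defines a map of complexes $\sK\to E$. It lifts $\varepsilon:\sP\to\cO$, and in degree $-d$ it is $\pm\langle-,J\rangle$. The construction involves no choices, so it is equivariant.
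\end{proof}

\subsection{Cohomology of the analytic logarithm sheaf}\label{sec:local}
Assume now that $S$ is affinoid and that $\Lie(A)$ is free, with basis $\partial_1,\dots,\partial_d$ and linear coordinates $z_1,\dots,z_d$. Choose $n$ so large that
\begin{enumerate}[(i)]
\item the exponential map identifies the polydisc $|z_i|\le|p^{n-2}|$ with an open subgroup of $A$ whose translate by $t$ does not meet $D$;
\item $p^{n-2}\partial_i\otimes\Zp(1)\subset\sH\otimes\cO^+$ for all $i$.
\end{enumerate}
We use the $z_i$ as functions on this translate and put
\[
u_i:=1+p^{-n}z_i,\qquad V:=\{|u_1|=\dots=|u_d|=1\}.
\]
Thus $\pi_V:V\to S$ is a relative affinoid torus which contains $t$. The group $\End_X(A)$ is finitely generated, so its image in $\End(\Lie(A))$ is bounded. Therefore a subgroup of finite index in $\Gamma$ acts on $\Lie(A)$ by matrices congruent to $1$ modulo $p$, and so preserves $V$. In this subsection and the next we replace $\Gamma$ by that subgroup.

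\begin{proposition}\label{prop:gysin}
The Gysin map induces a $\Gamma$-equivariant isomorphism
\[
\pi_{V*}\sP\otimes\omega\xrightarrow{\ \sim\ }R\pi_{V*}\sF(d)[d].
\]
\end{proposition}
\begin{proof}
Let $S'\to S$ be affinoid perfectoid over $\Cp$, such that $\sH$ and $\sH\langle t\rangle$ are trivial on $S'$ and an adapted basis exists. Such $S'$ form a basis of the topology. We trivialize $\Zp(1)$ and put
\[
V':=V\times_SS',\qquad R:=\cO(S')\langle u_1^{\pm1},\dots,u_d^{\pm1}\rangle .
\]
The $p$-power roots of the $u_i$ define an affinoid perfectoid cover $V_\infty\to V'$ with group $\Pi=\ZZ_p^d$. Its ring $R_\infty$ is the completed direct sum of the modules $Ru^\mu$ for $\mu\in(\ZZ[1/p]\cap[0,1))^d$. The $i$-th generator $\sigma_i$ of $\Pi$ multiplies $u^\mu$ by a root of unity $\zeta^{\mu_i}$, which is $1$ only if $\mu_i=0$. The usual computation \cite[Lemma 5.5]{Sch13a} shows that $H^1(V',\cO)=\Hom(\Pi,R)$ and that the torsion of $H^1(V',\cO^+)$ is killed by $p^2$.

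We have $dz_i=p^nu_i\cdot du_i/u_i$. By (HT1) and (HT2), applied on the geometric fibres, the class of $\sT$ in $\Hom(\Pi,\sH\otimes R)$ is
\[
\sigma_i\mapsto w_i:=\pm p^nu_i\partial_i .
\]
The $w_i$ form a basis of $W\otimes R$. By (ii) this cocycle takes values in $p^2\sH\otimes\cO^+$. By (i) the map $[p^2]$ has a section over $V'$, so $\sT$ is induced from a torsor under $p^2\sH$. The two resulting classes in $H^1(V',p^2\sH\otimes\cO^+)$ differ by a torsion element. They therefore agree in $H^1(V',\sH\otimes\cO^+)$.

Pushing out along $\exp$, we find that $\sF$ is free on $V_\infty$ with sections $R_\infty\langle p^{-2}\sH\rangle$, and that $\sigma_i$ acts on the $\mu$-component by $\zeta^{\mu_i}\exp(w_i)$. The sheaf $\sR$ is acyclic on affinoid perfectoid spaces over $S'$, since $\sR^+$ is a completed direct sum of copies of $\cO^+$. So $H^*(V',\sF)$ is computed by the Koszul complex of the operators $\sigma_i-1$.

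If $\mu_i\ne0$, then $|\zeta^{\mu_i}-1|\ge|p|$, while $\exp(w_i)\equiv1$ modulo $p^2$. Hence $\sigma_i-1$ has an inverse of norm at most $|p|^{-1}$ on the $\mu$-component. The completed sum of the components with $\mu\neq0$ is therefore acyclic. On the component $\mu=0$, the operator $\sigma_i-1$ is $w_i$ times a unit. We conclude that
\begin{equation}\label{eq:local-cohomology}
H^i(V',\sF)=0\quad(i\ne d),\qquad H^d(V',\sF)\cong R\langle p^{-2}\sH\rangle/(W).
\end{equation}

Thus $R^i\pi_{V*}\sF$ vanishes for $i\ne d$, and $W$ acts by zero on $R^d\pi_{V*}\sF$. The spectral sequence with terms $R^b\pi_{V*}\sF\otimes\bigwedge^aW$, which converges to $R^{b-a}\pi_{V*}\sK$, has one row and zero differentials. In total degree $0$ it says that $g$ maps $\pi_{V*}\sP$ isomorphically to $R^d\pi_{V*}\sF\otimes\bigwedge^dW$. The map in the proposition is equivariant by its definition.
\end{proof}

\begin{definition}
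We let $e\in H^{d-1}(S,\Gamma;\pi_{V*}\sP\otimes\omega)$ be the class with $g(e)=\pol|_V$.
\end{definition}

\subsection{The constant term}
The class $e$ takes the place of the logarithmic derivative of a Coleman power series. We now compute its augmentation at $t$.

\begin{proposition}\label{prop:constant}
For $\gamma\in H_{d-1}(\Gamma,\ZZ)$ one has $\varepsilon(t^*e)/\gamma=\pm\EK(t)(\gamma)$ in $H^0(S,\omega)$.
\end{proposition}
\begin{proof}
It suffices to check this at the $\Cp$-points of $S$. So let $A$, $U$ and $V$ denote the fibres over such a point. By (HT1), the top cohomology sheaf of $R\eta_*\cO(d)$ is $\Omega^d$, in degree $d$. For a $\Gamma$-stable open $Y\subset A$, truncation gives maps
\[
\hT:H^{i+d}(Y,\Gamma;\cO(d))\to H^i(Y,\Gamma;\Omega^d)
\]
to analytic coherent cohomology. They commute with restrictions, with boundary maps and with traces along finite \'etale maps.

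The cycle class of a point with local equations $z_1,\dots,z_d$ is, up to sign, the iterated Mayer--Vietoris boundary of $\kappa(z_1)\cup\dots\cup\kappa(z_d)$. The map $\hT$ sends this product to $dz_1\cdots dz_d/z_1\cdots z_d$, whose iterated boundary is the fundamental class. So $\hT(\pol^0)$ has residue $\pm[\alpha]$. It is $\theta$-invariant, and Lemma \ref{lem:EK} gives
\[
\hT(\pol^0)=\pm\EK .
\]

By \eqref{eq:local-cohomology} and Proposition \ref{prop:gysin}, the fibre of $e$ lies in $H^{d-1}(\Gamma,H^0(V,\sP\otimes\omega))$. As $V$ is affinoid, $\hT(\pol^0)|_V$ is the image of $e$ under the map of $\Gamma$-modules
\[
H^0(V,\sP\otimes\omega)\xrightarrow{\ g\ }H^d(V,\sF(d))\xrightarrow{\ \varepsilon\ }H^d(V,\cO(d))=H^0(V,\Omega^d).
\]
It remains to show that this map is $\pm\varepsilon$, and for this we may forget $\Gamma$. Extend $dz_i:W\to\Cp(1)$ to a linear form on $\sH\otimes\Cp$. Let $f_i$ be the natural map from $\sB$ to the push-out of $\sT$ along this form. Then $J(f_1,\dots,f_d)$ is the constant $dz_1\wedge\dots\wedge dz_d$, and $[f_i]=\pm dz_i$ in $H^1(V,\cO(1))$ by (HT2). The claim now follows from Lemma \ref{lem:jacobian}.
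\end{proof}

\subsection{The reciprocity law}
We return to the original group $\Gamma$.

\begin{theorem}[Explicit reciprocity law]\label{thm:reciprocity}
Let $S$ be a smooth affinoid over $L$ with a morphism to $X$, such that $\Lie(A)$ is free on $S$. Let $f_1,\dots,f_d$ be coordinates over $t:S\to A$ which are $\Gamma$-invariant, where $\Gamma$ acts trivially on the torsors $\sE_i$. Then for every $\gamma\in H_{d-1}(\Gamma,\ZZ)$ one has
\[
\big\langle\EI(t),J(f_1,\dots,f_d)\big\rangle/\gamma=\pm[f_1]\cup\dots\cup[f_d]\otimes\EK(t)(\gamma)
\]
in $H^d(S,\sM_1\otimes\dots\otimes\sM_d\otimes\omega)$.
\end{theorem}
\begin{proof}
Both sides are additive in $\gamma$ and lie in a $\Qp$-vector space. For any subgroup of finite index, a non-zero multiple of $\gamma$ comes from its homology. So we may assume that $\Gamma$ preserves $V$. Then $\EI(t)=g(t^*e)$, and Lemma \ref{lem:jacobian} gives
\[
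\langle\EI(t),J\rangle=\pm[f_1]\cup\dots\cup[f_d]\cup\varepsilon(t^*e).
\]
Take the slant product with $\gamma$ and apply Proposition \ref{prop:constant}.
\end{proof}

\begin{remark}
Invariant coordinates exist in every dimension. Let $A$ have real multiplication by a field of degree $d$, and let $\Gamma$ consist of totally positive units. For large $L$, a point $y\in\sH\langle t\rangle$ has components $y_\sigma$ indexed by the embeddings of the field. Consider the locus where their images $\bar y_\sigma$ in $\Lie(A^\vee)^*$ vanish nowhere on $\sB$. There the line through $y_\sigma$ is a coordinate with values in the splittings of the $\sigma$-part of (HT2). The Jacobian is $\prod_\sigma\bar y_\sigma^{-1}$, so the theorem computes the moment of $\EI(t)$ of weight $(-1,\dots,-1)$.
\end{remark}

\section{The Euler system}

\subsection{Shimura curves}\label{sec:shimura}
Let $B$ be an indefinite quaternion division algebra over $\QQ$ of discriminant $\Delta$, with maximal order $O_B$. We identify $B\otimes\RR$ with $M_2(\RR)$ and write $\det$ for the reduced norm. Let $N$ be divisible by $p$ and by $\Delta$, and assume $(c,N)=1$.

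From now on $X$ is the smooth projective curve over $\QQ$ which classifies pairs $(A,t)$, where $A$ is an abelian surface with an action of $O_B$ and $t$ generates $A[N]$ over $O_B$ (see \cite[III]{BC}). The group
\[
\Gamma:=\{\gamma\in O_B^\times\mid\gamma\equiv1\bmod N\}
\]
acts on the universal surface and fixes $t$. Its elements have norm $1$, so it acts trivially on $\omega$. Every complex fibre is of the form
\[
A_\tau=\CC^2/O_Bv_\tau,\qquad v_\tau:=\binom{\tau}{1},\quad\tau\in\CC\setminus\RR .
\]
We write $\sgn\tau$ for the sign of $\operatorname{Im}\tau$.

Choose $\xi\in O_B$ with $\xi^2=-\Delta$. There is a unique principal polarization of $A$ whose Rosati involution is $b\mapsto\xi^{-1}\bar b\xi$ (loc.\ cit.). Its Weil pairing defines a quadratic form
\[
\nu:\widehat TA\to\widehat\ZZ(1),\qquad\nu(x):=\tfrac12\langle\xi x,x\rangle
\]
on the full Tate module. After replacing $\xi$ by $-\xi$ if necessary, one has
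\begin{equation}\label{eq:nu}
\nu(bv_\tau)=2\pi i\,\sgn(\tau)\det(b)
\end{equation}
on $A_\tau$. This formula shows that $\nu$ is integral and that $\nu(bx)=\det(b)\nu(x)$. It also shows that $\nu(\varphi x)=n\nu(x)$ for an $O_B$-linear isogeny $\varphi$ of degree $n^2$, and that $x$ generates $T_\ell A$ if and only if $\nu(x)$ generates $\ZZ_\ell(1)$. We write $x/M$ for the image of $x$ in $A[M]$.

The bilinear form $\nu(x+x')-\nu(x)-\nu(x')=\langle\xi x,x'\rangle$ comes from an isogeny $A\to A^\vee$, which identifies $\Lie(A^\vee)^*$ with $\Lie(A)^*$. The Kodaira--Spencer map thus becomes a bilinear form on $\Lie(A)^*$ with values in $\Omega^1_X$. We compute it on $A_\tau$. The kernel of the projection $M_2(\CC)=H_1(A_\tau,\CC)\to\CC^2$ consists of the matrices $(a,-\tau a)$ with $a\in\CC^2$. By \eqref{eq:nu} such a matrix corresponds to the linear form $2\pi i\sgn(\tau)\det(a,-)$ on $\CC^2$, and its derivative projects to $-a\,d\tau$. So the bilinear form is alternating. It defines a map $\KS:\omega\to\Omega^1_X$ with
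\begin{equation}\label{eq:KS}
\KS(dz_1\wedge dz_2)=\pm\frac{\sgn\tau}{2\pi i}\,d\tau .
\end{equation}

The curve $X_m:=X\times\Spec\QQ(\mu_m)$ classifies triples $(A,t,\zeta)$, where $\zeta$ generates $\mu_m=\widehat\ZZ(1)/m$. For $n$ prime to $Nm$ we put
\[
T_n(A,t,\zeta):=\sum_\varphi(A',\varphi t,\zeta^n),\qquad\langle n\rangle(A,t,\zeta):=(A,nt,\zeta^{n^2}),
\]
where $\varphi:A\to A'$ runs through the quotients by $O_B$-stable subgroups of order $n^2$. Finally, the map
\[
\iota:\CC\setminus\RR\to X_m(\CC),\qquad\tau\mapsto\big(A_\tau,\,v_\tau/N,\,e^{2\pi i\sgn(\tau)/m}\big)
\]
is invariant under the action of $\Gamma$ by M\"obius transformations. We let $\gamma^+$ be the image of a path from $i$ to $\gamma i$, and $\gamma^-$ the image of the complex conjugate path.

\subsection{Zeta classes and norm relations}
Let $m$ be prime to $c$ and put $M:=Nm$. Over $X_m$ consider
\[
Z_m:=\{x/M\in A[M]\mid x/N=t,\ \nu(x)\equiv\zeta\bmod m\}.
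\]
This is a $\Gamma$-stable subscheme of $U$, finite \'etale over $X_m$. If $y\in\sT$ lies over $x/M\in Z_m$, then $My\in\sH$ is congruent to $x$ modulo $M$. As $p\mid N$, the element $\nu(My)$ generates $\Zp(1)$.

\begin{definition}
For $k\in\ZZ$ and $\gamma\in\Gamma$, viewed as a class in $H_1(\Gamma,\ZZ)$, the \emph{zeta class} is
\[
z^k_m(\gamma):=I\big(Z_m,\nu(My)^{\otimes(k-2)}\big)/\gamma\in H^2(X_m,\Zp(k)).
\]
\end{definition}

\begin{proposition}[Norm relations]\label{prop:norm}
Let $\ell\nmid c$ be a prime. The trace of $z^k_{m\ell}(\gamma)$ to $X_m$ is $z^k_m(\gamma)$ if $\ell\mid M$. Otherwise it is
\[
\big(1-\ell^{k-2}T_{\ell*}+\ell^{2k-3}\langle\ell\rangle_*\big)z^k_m(\gamma).
\]
\end{proposition}
\begin{proof}
Put $F:=\nu(M\ell y)^{\otimes(k-2)}$. The trace is $I(Z,F)/\gamma$, where $Z\subset[\ell]^{-1}Z_m$ consists of those $x/M\ell$ for which $x$ generates $T_\ell A$. If $\ell\mid M$, this condition is automatic and we conclude by Lemma \ref{lem:distribution}.

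Let $\ell\nmid M$. Then $T_\ell A/\ell\cong M_2(\mathbb F_\ell)$ has $\ell+1$ simple submodules, and every non-zero element which is not a generator lies in exactly one of them. So the characteristic function of the set of generators is
\begin{equation}\label{eq:sieve}
1_{T_\ell A}-\sum_{H}1_{H}+\ell\cdot1_{\ell T_\ell A},
\end{equation}
where $H$ runs through the submodules of index $\ell^2$.

Let $H$ be one of these submodules, or let $H=\ell T_\ell A$. Then $H$ is the image of an $O_B$-linear isogeny $\varphi:A'\to A$ of degree $n^2$, with $n=\ell$ or $n=\ell^2$. Define $\varphi':A\to A'$ by $\varphi\varphi'=\ell$. Let $P'=(A',t',\zeta')$ be the point of $X_m$ with $\varphi t'=t$ and $(\zeta')^n=\zeta$. The points $x/M\ell\in[\ell]^{-1}Z_m$ with $x_\ell\in H$ form the preimage of $Z_m(P')$ under $\varphi'$. Moreover $\nu(M\ell y)=n\,\nu(M\varphi'y)$. By Lemma \ref{lem:distribution}, the contribution of $H$ is $n^{k-2}$ times the pull-back of $z_m^k(\gamma)$ along $P'$.

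The sum over $H$ in \eqref{eq:sieve} is the trace along the finite \'etale cover of $X_m$ which parametrizes these submodules. It therefore gives $\ell^{k-2}T_{\ell*}$. The last term gives $\ell\cdot\ell^{2(k-2)}\langle\ell\rangle_*$.
\end{proof}

The Galois group acts on $H^2(X_{\overline\QQ},\Zp(1))$ through a finite quotient. The image of $z^1_m(\gamma)$ in this group is a norm from $\QQ(\mu_{mp^r})$ for every $r$. So it is infinitely divisible by $p$, and hence zero.

\begin{definition}
We let $\bz_m(\gamma)\in H^1(\QQ(\mu_m),\bT)$ be the class which $z^1_m(\gamma)$ defines in the Hochschild--Serre spectral sequence.
\end{definition}

\subsection{The dual exponential}\label{sec:exp}
Fix $\gamma\ne1$ in $\Gamma$. Choose $L$ and an isomorphism $B\otimes L\cong M_2(L)$ under which $\gamma$ is diagonal. Choose $r$ such that $p^{r-3}O_B$ maps to integral matrices, and put $M_1:=Mp^r$. Our aim is a formula which is additive in $\gamma$. So we replace $\gamma$ by a power and assume $\gamma\equiv1\bmod M_1$.

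Let $\rho:Z\to X_m$ be the finite \'etale cover $Z:=[p^r]^{-1}Z_m$. Over $Z$ the surface $A$ has a tautological section $t_1$, which is fixed by $\gamma^\ZZ$.

\begin{proposition}\label{prop:exp}
One has
\[
\exp^*\bz_m(\gamma)=\pm M_1^{-2}\,\rho_*\KS\big(\EK(t_1)(\gamma)\big).
\]
In particular $\exp^*\bz_m(\gamma)$ lies in $H^0(X_m,\Omega^1)$.
\end{proposition}
\begin{proof}
It suffices to prove this on a small closed disc $S$ around an arbitrary classical point of $X_m\otimes_\QQ L$. After enlarging $L$ and shrinking $S$, the cover $Z$ splits over $S$. We write $t_1$ for any one of its sections and put $x:=M_1y$. By Lemma \ref{lem:distribution},
\begin{equation}\label{eq:sum}
z_m^1(\gamma)|_S=\sum_{t_1}\big\langle\EI(t_1),\nu(x)^{-1}\big\rangle/\gamma .
\end{equation}
We are going to write $\nu(x)^{-1}$ as a Jacobian.

The action of $M_2(L)$ gives a decomposition $\sH\otimes L=\sV\oplus\sV$, with $\sV$ of rank two over $L$. Write $x=(x_1,x_2)$. Since $\nu(bx)=\det(b)\nu(x)$, we have $\nu(x)=\{x_1,x_2\}$ for a perfect alternating pairing $\{\,,\}:\sV\times\sV\to L(1)$. The sequence (HT2) is the sum of two copies of a sequence
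\begin{equation}\label{eq:HT-V}
0\to W_0\to\sV\otimes_L\cO\to Q_0\to0,
\end{equation}
where $W_0$ and $Q_0$ are invertible. A bar denotes the image in $Q_0$.

Let $y^0$ be a local section of $\sH\langle t_1\rangle$. Then $x^0:=M_1y^0$ generates $\sH$ over $O_B\otimes\Zp$. By the choice of $r$, we have on $\sB$
\begin{equation}\label{eq:ball}
x=(1+\beta)x^0\qquad\text{with }\beta\in pM_2(\sC^+).
\end{equation}

\emph{The first coordinate.} By \eqref{eq:ball}, $\nu(x)/\nu(x^0)$ lies in $1+p\sC^+$. So $f_1:=\log\nu(x)$ is a coordinate. Its values lie in the $\cO$-torsor obtained from the $\ZZ_p^\times$-torsor of generators of $\Zp(1)$ by push-out along $\log$. Thus $[f_1]=\pm\log\cyc$. It is $\gamma$-invariant because $\det\gamma=1$.

\emph{The second coordinate.} The sections $\bar x^0_1$ and $\bar x^0_2$ have no common zero, because $x^0$ is a generator. By \eqref{eq:ball}, the condition $|\bar x^0_2|\le|\bar x^0_1|$ does not depend on $y^0$. It therefore defines an open subset of $S$, and so does the opposite inequality. After shrinking $S$, and interchanging the two summands if necessary, we may assume that it holds on $S$. Then $\bar x_1/\bar x_1^0\in1+p\sC^+$. Hence the splitting $\bar x_1\mapsto x_1$ of \eqref{eq:HT-V} depends analytically on $x$. This is a coordinate $f_2$, with values in the torsor of splittings under $\sM_2:=\mathscr Hom(Q_0,W_0)$. It is $\gamma$-invariant because $\gamma$ multiplies $x_1$ by a scalar.

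\emph{The Jacobian.} We identify $\bigwedge^2W=W_0\otimes W_0$ with $\sM_2(1)$ by sending $w_1\otimes w_2$ to $\{-,w_2\}w_1$. This gives $\sM_2\otimes\omega=\cO(1)$. By (HT3) and the definition of $\KS$, the class $[f_2]\in H^1(S,\omega^{-1}(1))$ is $\pm\KS$. For $w_1,w_2\in W_0$ we compute
\[
d_Wf_1(0,w_2)=M_1\frac{\{x_1,w_2\}}{\nu(x)},\qquad d_Wf_2(w_1,0)=M_1\frac{w_1}{\bar x_1},\qquad d_Wf_2(0,w_2)=0 .
\]
Therefore $J(f_1,f_2)=\pm M_1^2\,\nu(x)^{-1}$.

Now apply Theorem \ref{thm:reciprocity}, with base $Z$ and group $\gamma^\ZZ$, to each term of \eqref{eq:sum}. The image of $z^1_m(\gamma)$ in $H^2(S,\cO(1))$ is
\[
\pm M_1^{-2}\log\cyc\cup\sum_{t_1}\KS\big(\EK(t_1)(\gamma)\big).
\]
We project this class to $H^1(L,H^1(S_\Cp,\cO(1)))=H^0(S,\Omega^1)\cdot\log\cyc$. By (HT4) and the functoriality of the Hochschild--Serre spectral sequence, the result is also $\pm\exp^*\bz_m(\gamma)|_S\cdot\log\cyc$.
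\end{proof}

\section{The relation with $L$-values}

\subsection{The Eisenstein--Kronecker class over $\CC$}
Let $A=\CC^2/\Lambda$ be a complex fibre. Here $\Lie(A)$ is identified $O_B$-linearly with $\CC^2$, and this identification is unique up to a scalar. Put $h(z):=|z_1|^2+|z_2|^2$ and $h':=h\circ\gamma$. On $\CC^2\setminus\{0\}$ define the forms
\[
K:=\partial\log h\wedge\bar\partial\partial\log h,\qquad b:=\partial\log h'\wedge\partial\log h .
\]
Both are invariant under scalars, and $K$ is the Bochner--Martinelli form.

Let $p_i:=\partial\log h/\partial z_i$, and define $p_i'$ in the same way from $h'$. Euler's identities $z_1p_1+z_2p_2=z_1p_1'+z_2p_2'=1$ give
\begin{equation}\label{eq:BM}
K=\bar\partial\Big(\frac{p_1}{z_2}\Big)dz_1dz_2=-\bar\partial\Big(\frac{p_2}{z_1}\Big)dz_1dz_2,\qquad b=\frac{p_1'-p_1}{z_2}\,dz_1dz_2 .
\end{equation}
Hence $\bar\partial K=0$ and $\bar\partial b=\gamma^*K-K$. As $p_1/z_2+p_2/z_1=1/z_1z_2$, the residue of $K$ at $0$ is up to sign the fundamental class.

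We regard $\alpha$ as a $\Lambda$-periodic function on $c^{-1}\Lambda$. It has mean zero. Let $F$ be a smooth form on $\CC^2\setminus\{0\}$ which is homogeneous under positive scalars, and let $\Phi$ be a smooth function with compact support which is $1$ near $0$. Put
\[
\Sigma F(z):=\lim_{R\to\infty}\sum_\lambda\alpha(\lambda)\,F(z-\lambda)\,\Phi\big((z-\lambda)/R\big).
\]
For any test function $\Psi$, Poisson summation shows that $\sum_\lambda\alpha(\lambda)\Psi((z-\lambda)/R)$ and its derivatives decrease faster than any power of $R$. Apply this to the product of $F$ with a difference of two cut-off functions, or with $\bar\partial\Phi$. It follows that the limit exists, is smooth off $D$ and is independent of $\Phi$. It also follows that $\Sigma$ commutes with $\bar\partial$ and with $\gamma^*$.

Let $\|\cdot\|^2$ be a positive multiple of $h$. The same estimate shows that $\Sigma(F\|\cdot\|^{-2s})$ is entire in $s$, locally uniformly in $\Lambda$. For large $\operatorname{Re}s$ it is given by the absolutely convergent sum.

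\begin{proposition}\label{prop:complex}
If $t_1\in U$ is a torsion point fixed by $\gamma$, then $\EK(t_1)(\gamma)=\pm\Sigma b(t_1)$.
\end{proposition}
\begin{proof}
We have $\bar\partial\Sigma K=0$ and $\bar\partial\Sigma b=\gamma^*\Sigma K-\Sigma K$. So the pair $(\Sigma K,\Sigma b)$ is an equivariant Dolbeault cocycle and defines a class in $H^1(U,\gamma^\ZZ;\Omega^2)$. Its residue is $\pm[\alpha]$, because $\Sigma K-\alpha(\lambda)K(z-\lambda)$ is smooth near $\lambda$. Both forms are fixed by $\theta$, because $K$ and $b$ are invariant under scalars and $[a]_*\alpha=\alpha$. By Lemma \ref{lem:EK} the class is $\pm\EK$. Its value on $\gamma$ at $t_1$ is $\pm\Sigma b(t_1)$.
\end{proof}

\subsection{An archimedean integral}
Let $\mathfrak H$ be the upper or the lower half plane, and let $\tau_0$ be $i$ or $-i$ accordingly. Put
\[
\ch(\tau):=\frac{h(v_\tau)}{2|\operatorname{Im}\tau|},\qquad G(\tau):=\log\frac{h'(v_\tau)}{h(v_\tau)}=\log\frac{\ch(\gamma\tau)}{\ch(\tau)} .
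\]
Thus $\ch(\tau)$ is the hyperbolic cosine of the distance from $\tau$ to $\tau_0$, and $G$ is smooth on $\mathbb P^1(\CC)$. By \eqref{eq:BM},
\begin{equation}\label{eq:b}
b(v_\tau)=\frac{\partial G}{\partial\tau}\,dz_1dz_2 .
\end{equation}

\begin{lemma}\label{lem:arch}
Let $\psi$ be an antiholomorphic $1$-form on $\mathfrak H$ which is bounded for the hyperbolic metric. Then
\[
\frac1{2\pi i}\int_{\mathfrak H}\ch(\tau)^{-s}\,\partial G\wedge\psi
\]
converges absolutely and is holomorphic for $\operatorname{Re}s>0$. As $s\to0^+$ it tends to $\int_{\tau_0}^{\gamma^{-1}\tau_0}\psi$.
\end{lemma}
\begin{proof}
Identify $\mathfrak H$ with the unit disc by a coordinate $q$ which vanishes at $\tau_0$. Let $q_1$ be the coordinate of $\gamma^{-1}\tau_0$. Then $\ch=(1+|q|^2)/(1-|q|^2)$ and $\psi/d\bar q=O((1-|q|)^{-1})$, which gives the convergence. By Cauchy's estimate, $\psi=\sum_{k\ge1}a_k\,d(\bar q^k)$ with bounded $a_k$.

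The function $G$ is smooth on the closed disc. Integrating first over circles, we find that $\int\ch^{-s}\partial G\wedge d(\bar q^k)=O(k^{-2})$, uniformly for $s\ge0$. So we may pass to the limit term by term. On the unit circle $G=\log|1-\bar q_1q|^2+\mathrm{const}$. Stokes' theorem gives
\[
\int_{|q|<1}\partial G\wedge d(\bar q^k)=\oint\log|1-\bar q_1q|^2\,d(q^{-k})=2\pi i\,\bar q_1^{\,k}.
\]
The limit is therefore $\sum_ka_k\bar q_1^{\,k}=\int_0^{q_1}\psi$.
\end{proof}

\subsection{The main result}
The operators $T_n^*$ on the antiholomorphic $1$-forms of $X_m(\CC)$ can be diagonalized simultaneously. By the Jacquet--Langlands correspondence \cite{JL}, the eigenvalues of
\[
\bL(s)=\sum_{(n,M)=1}T_n^*\,n^{-s}
\]
are $L$-functions of newforms of weight two, with the Euler factors at $M$ removed. So $\bL(s)$ is entire.

\begin{theorem}[Zeta classes and $L$-values]\label{thm:main}
Let $\gamma\in\Gamma$ and $(m,c)=1$. Then $\exp^*\bz_m(\gamma)$ lies in $H^0(X_m,\Omega^1)$, and for every antiholomorphic $1$-form $\psi$ on $X_m(\CC)$ one has
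\[
\int_{X_m(\CC)}\exp^*\bz_m(\gamma)\wedge\psi=\pm\int_{\gamma^+-\gamma^-}\big(c^4-c^2\langle c\rangle_*\big)\,\bL(1)\,\psi .
\]
\end{theorem}
\begin{proof}
Both sides are additive in $\gamma$, so we may assume that we are in the situation of Section \ref{sec:exp}. The rationality is then part of Proposition \ref{prop:exp}.

On $\Lie(A_\tau)$ put $\|\cdot\|^2:=h/2|\operatorname{Im}\tau|$. This is the multiple of $h$ for which the lattice has a certain fixed covolume, so it depends only on the surface. For $\operatorname{Re}s>1$ define a smooth $(1,0)$-form on $X_m(\CC)$ by
\[
\Xi(s):=\sum_{\substack{x\in H_1(A,\ZZ)\\ x/M\in Z_m}}\KS\big(b(x)\big)\,\|x\|^{-2s}.
\]
The coefficient of $b$ is homogeneous of degree $-2$, and $cZ_m=\langle c\rangle^*Z_m$. Summing over the points $t_1$ in a fibre of $\rho$, we get
\[
M_1^{-2}\sum_{t_1}\KS\big(\Sigma(b\|\cdot\|^{-2s})(t_1)\big)=M_1^{2s}\big(c^4\,\Xi(s)-c^{2+2s}\langle c\rangle^*\Xi(s)\big).
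\]
The left hand side is entire in $s$. By Propositions \ref{prop:exp} and \ref{prop:complex}, its value at $0$ is $\pm\exp^*\bz_m(\gamma)$. So the integral we want is, up to sign, the value at $s=0$ of the entire function which continues
\begin{equation}\label{eq:integral}
\int_{X_m(\CC)}\Xi(s)\wedge\psi_s,\qquad\psi_s:=\big(c^4-c^{2+2s}\langle c\rangle_*\big)\psi .
\end{equation}

We unfold this integral. Consider a point $P=(A,t,\zeta)$ together with an element $x\in H_1(A,\ZZ)$ such that $x/M\in Z_m$. The lattice $O_Bx$ has index $n^2$ in $H_1(A,\ZZ)$, for some $n$ prime to $M$. There are a unique $\tau\in\CC\setminus\RR$ and a unique $O_B$-linear identification $\Lie(A)=\CC^2$ with $x=v_\tau$. They give an isogeny $A_\tau\to A$ of degree $n^2$. It maps $v_\tau/N$ to $t$, and $\zeta=e^{2\pi in\sgn(\tau)/m}$ by \eqref{eq:nu}. Thus it exhibits $P$ as a term of $T_n(\iota(\tau))$. Conversely, every term of $T_n(\iota(\tau))$ arises from exactly one pair $(P,x)$.

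The forms $\nu$ and $\|\cdot\|^2$ of $A$ are $n$ times those of $A_\tau$. By \eqref{eq:KS} and \eqref{eq:b}, the summand of $\Xi(s)$ indexed by $x$ is
\[
\pm\frac{\sgn\tau}{2\pi i}\,n^{-1-s}\ch(\tau)^{-s}\,\partial G .
\]
Hence, for $\operatorname{Re}s>1$, the integral \eqref{eq:integral} equals
\[
\pm\frac1{2\pi i}\int_{\CC\setminus\RR}\sgn(\tau)\ch(\tau)^{-s}\,\partial G\wedge\iota^*\big(\bL(1+s)\psi_s\big).
\]
Here $\bL(1+s)\psi_s$ is an entire function with values in a finite dimensional space. The pull-backs of the forms in this space are bounded, because $X_m(\CC)$ is compact. By Lemma \ref{lem:arch} the identity extends to $\operatorname{Re}s>0$, and we can let $s$ tend to $0$. The paths from $\tau_0$ to $\gamma^{-1}\tau_0$ in the two half planes have the homology classes $-\gamma^+$ and $-\gamma^-$. This gives the formula.
\end{proof}

We finish by writing this out for an elliptic curve. Let $E/\QQ$ have conductor dividing $N$ and multiplicative reduction at the primes dividing $\Delta$. Let $\omega_E\ne0$ be an invariant differential over $\QQ$. By modularity, the Jacquet--Langlands correspondence and the isogeny theorem, there is a morphism $\phi:X\to E$ over $\QQ$ with the following properties. It is non-constant on each geometric component, it is invariant under the diamond operators, and $T_n^*\phi^*\omega_E=a_n(E)\phi^*\omega_E$ for $(n,N)=1$.

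Put $\Omega_\gamma:=\int_{\gamma^+}\phi^*\omega_E$. These numbers form a subgroup of finite index in the period lattice. So we can choose $\gamma$ such that $\Omega_\gamma$ is neither real nor purely imaginary. We embed $\QQ(\mu_m)$ in $\CC$ by $\zeta\mapsto e^{2\pi i/m}$ and write $\sigma_j$ for the automorphism $\zeta\mapsto\zeta^j$.

\begin{corollary}
The classes $\phi_*\bz_m(\gamma)\in H^1(\QQ(\mu_m),T_pE)$ form an Euler system, with Euler factors $1-a_\ell(E)\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2}$. One has $\exp^*\phi_*\bz_m(\gamma)=\lambda_m\omega_E$ with $\lambda_m\in\QQ(\mu_m)$. For every Dirichlet character $\chi$ modulo $m$,
\[
\sum_{j\in(\ZZ/m)^\times}\chi(j)\sigma_j(\lambda_m)=\pm\big(c^4-c^2\bar\chi(c)^2\big)\,\frac{\overline{\Omega}_\gamma-\chi(-1)\Omega_\gamma}{\int_{E(\CC)}\omega_E\wedge\bar\omega_E}\;L^{(Nm)}(E,\chi,1),
\]
where the Euler factors at $Nm$ are omitted. In particular, the left hand side is non-zero if and only if $L(E,\chi,1)\ne0$.
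\end{corollary}
\begin{proof}
The first assertion follows from Proposition \ref{prop:norm}. For the formula, let $\psi$ be the form which equals $\chi(j)\phi^*\bar\omega_E$ on the part of $X_m(\CC)$ where $\zeta=e^{2\pi ij/m}$. Then $T_n^*\psi=a_n(E)\chi(n)\psi$ and $\langle c\rangle_*\psi=\bar\chi(c)^2\psi$. The integrals of $\psi$ over $\gamma^+$ and $\gamma^-$ are $\overline\Omega_\gamma$ and $\chi(-1)\Omega_\gamma$. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
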